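# Higher-$U(2,2)$-spin fields from their tensor operator algebras: rigidity of quantum AdS space

Claude

*Autonomous unpublished manuscript*

**Abstract.** The interpretation of $U(2,2)$ tensor operator algebras in terms of quantum fields on AdS$_5$ is sharpened to a reconstruction theorem. For every unitary positive-energy field (massive, massless or doubleton), the abstract Lie algebra of its tensor operators is shown to determine its energy and both of its spins. The only ambiguities are parity and the exchange $\Delta\leftrightarrow4-\Delta$ of the two quantizations of light scalars and spinors. The factor algebras $\mathcal L_{\vec\rho}$, proposed as quantum AdS spaces, are also classified up to isomorphism, for every simple Lie algebra and all complex values of the Casimir operators. This extends Dixmier's theorem on $sl(2)$ to arbitrary rank. Isomorphisms are not assumed to preserve a filtration or a space-time subalgebra.

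## 1. Introduction

Infinite-dimensional symmetries are expected to constrain a quantum theory very strongly, and one may ask how much physics is stored in their bare commutation relations. The question matters most when space-time itself is to be replaced by an algebra, because there is then no preferred isometry subalgebra and no preferred notion of spin.

In two dimensions the answer is known. The wedge subalgebras of $\mathcal W_\infty$ and $\mathcal W_{1+\infty}$ belong to the family $\mathcal L_\rho(sl(2))$, obtained by giving the Casimir operator a value $\rho$ in the enveloping algebra [1]. Different values of $\rho$ give non-isomorphic algebras [2, 3].

Calixto [4, 5] studied the corresponding family $\mathcal L_{\vec\rho}(u(N_+,N_-))$. He interpreted $U(2,2)$ tensor operator algebras in terms of higher-spin fields on AdS$_5$, and proposed them as noncommutative AdS spaces. His construction leads from fields to algebras, and leaves open whether the field can be recovered. The members of the family are described in [4] as non-isomorphic, but this is not proved there. It also needs qualification, since the linear Casimir drops out and charge conjugation identifies different members.

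Here we settle both questions. All algebras are complex and $\hbar=1$. Let $\mathfrak g$ be a simple Lie algebra with root system $\Phi$ and half-sum of positive roots $\delta$. For a complex weight $\lambda$, let $\mathcal L_\lambda(\mathfrak g)$ be the quotient of $\mathcal U(\mathfrak g)$ in which the Casimir operators take their values at highest weight $\lambda-\delta$.

**Result I.** *As Lie algebras, or as associative algebras,*
$$\mathcal L_\lambda(\mathfrak g)\simeq\mathcal L_\mu(\mathfrak g)\iff\mu\in\mathrm{Aut}(\Phi)\,\lambda .\tag{1}$$

For $u(N_+,N_-)$ the condition reads $\mu_\alpha=\epsilon\lambda_{\sigma(\alpha)}+c$, with a sign $\epsilon$, a permutation $\sigma$ and a constant $c$.

A field on AdS$_5$ carries only a proper quotient of $\mathcal L_\lambda(sl(4))$. If $\mathcal H$ is the span of its one-particle energy eigenstates, this quotient is
$$\mathcal L(\mathcal H)=\mathcal U(sl(4))/\mathrm{Ann}\,\mathcal H .$$
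In second quantization it is the Lie algebra of the bilinears $\sum\langle k|T|l\rangle\,\hat a_k^\dagger\hat a_l$, with $T$ a tensor operator. The non-trivial unitary irreducible positive-energy representations of the universal cover of $SU(2,2)$ are labelled by a lowest energy $\Delta$ and spins $j_1,j_2$. With $\ell=j_1+j_2$, they are [6]:

- *massive* (long): $\Delta>\ell+2$ with $j_1j_2\ne0$, or $\Delta>\ell+1$ with $j_1j_2=0$;
- *massless*: $\Delta=\ell+2$ with $j_1j_2\neq0$;
- *doubletons*: $\Delta=\ell+1$ with $j_1j_2=0$.

**Result II.** *For any two such representations, as Lie algebras or as associative algebras,*
$$\mathcal L(\mathcal H)\simeq\mathcal L(\mathcal H')\iff\{j_1,j_2\}=\{j_1',j_2'\}\ \text{ and }\ \begin{cases}\Delta'=\Delta,\ \text{ or}\\ \Delta'=4-\Delta\ \text{ with both fields massive.}\end{cases}\tag{2}$$

The second alternative occurs only for scalars with $1<\Delta<3$ and spinors with $\frac32<\Delta<\frac52$. These are the windows in which one bulk mass admits two quantizations (cf. [7]).

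To our knowledge, neither classification was available beyond rank one. Losev [8] classified quantizations of symplectic singularities, which include the $\mathcal L_\lambda(\mathfrak g)$, up to *filtered* isomorphism. Arbitrary isomorphisms have been treated for Kleinian surfaces of types A and D [9]. Structure constants and traces of the doubleton algebras are given in [10].

The closest work in method is Tikaradze's solution of the Morita problem for products of Kleinian symplectic reflection algebras [11]. From it we take the device of specializing all parameters to a prime field (see also [12]). We rely on the theory of differential operators in prime characteristic of Bezrukavnikov, Mirković and Rumynin [13]. The idea of reading $\lambda$ at the subregular orbit is suggested by Jantzen's dimension formulas [14]. Our contribution is to extract from these structures invariants of the abstract algebra, and to show that they are complete.

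Section 2 sets up the reduction to prime characteristic and illustrates it with AdS$_2$. Section 3 develops the general construction and proves (1). Section 4 treats fields on AdS$_5$ and proves (2). Section 5 contains the conclusions. A statement about vector bundles on surfaces is proved in the Appendix.

## 2. Tensor operator algebras and collapse in prime characteristic

### 2.1 Commutators determine products

Each algebra $A$ considered here has the form $\mathcal U(\mathfrak g)/\mathrm{Ann}\,L$, with $L$ an infinite-dimensional irreducible highest-weight module. For $\mathcal L_\lambda$ one takes an irreducible Verma module [15]. Hence $A$ is prime and satisfies no polynomial identity. Its extended centroid embeds in $\mathrm{End}_AL$, and so equals $\mathbb C$.

We use Brešar's theorem [16]. It concerns a Lie isomorphism $\theta$ between prime rings of characteristic $\ne2$, neither of which satisfies the standard identity of degree four. It states that $\theta=\varphi+\tau$ or $\theta=-\varphi+\tau$, where $\varphi$ is an injective homomorphism, respectively antihomomorphism, into the central closure, and $\tau$ takes values in the extended centroid.

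In our case $\varphi$ maps $A$ to $A'$ and $\tau$ is scalar-valued. Scalars are mapped to scalars. For $c\in\mathbb C$ and non-scalar $a$, linearity of $\theta$ gives $\varphi(c)\varphi(a)\equiv c\,\varphi(a)$ modulo $\mathbb C$. Thus $\varphi(c)=c$, and $\varphi$ is linear and onto.

Finally, the Chevalley antiautomorphism preserves $\mathrm{Ann}\,L$, because $L$ has a nondegenerate contravariant form. So $A\simeq A^{\rm op}$. Two of our algebras are therefore isomorphic as Lie algebras exactly when they are isomorphic as associative algebras, and we consider only associative isomorphisms from now on.

### 2.2 Reduction modulo $p$

Since $\mathcal U(\mathfrak g)$ is Noetherian, $A$ and $A'$ are finitely presented. An isomorphism between them, together with its inverse, amounts to finitely many identities. It is therefore defined over a finitely generated ring $S\subset\mathbb C$, as an isomorphism $A_S\simeq A'_S$ of the $S$-algebras with the same presentations. We may enlarge $S$ by finitely many elements, in particular by inverses of nonzero numbers.

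Any such ring admits homomorphisms $S\to\mathbb F_p$ for infinitely many primes $p$ [11, Thm. 4.1]. We always fix $S$ first and then choose such a homomorphism with $p$ large. With $k=\overline{\mathbb F}_p$ and $A_k=A_S\otimes_Sk$, we obtain
$$A_k\simeq A_k' .\tag{3}$$
All parameters now lie in $\mathbb F_p$, and *any finite list of nonzero numbers, fixed in advance, remains nonzero*.

### 2.3 The case of AdS$_2$

Over $\mathbb C$, the algebra $\mathcal L_\lambda(sl(2))$, with $\rho=(\lambda^2-1)/4$, collapses to a matrix algebra only when $\lambda$ is a nonzero integer. After reduction it always does. If $\bar\lambda\in\{0,\dots,p-1\}$ represents $\lambda$, the irreducible modules have dimensions $\bar\lambda$ (when nonzero), $p-\bar\lambda$ and $p$.

Thus (3) forces $\mu^2-\lambda^2$ to vanish in $\mathbb F_p$. If this number were nonzero in $\mathbb C$, we could have inverted it in $S$. Hence $\mu=\pm\lambda$, which is Dixmier's theorem. In higher rank we shall replace these dimensions by degrees of vector bundles.

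## 3. Quantum spaces from flag manifolds

### 3.1 General construction

We work over $k$. Let $X$ be either the full flag manifold of $\mathfrak g$, or the Grassmannian of planes in $k^4$. Put $d=\dim X$ and $Y=T^*X$, and let $F$ be the Frobenius map. Frobenius twists are suppressed, as these varieties are defined over $\mathbb F_p$. The moment map $\pi:Y\to\mathcal N$ has as its image the nilpotent cone or the variety $\{e\in sl(4):e^2=0\}$, respectively.

The following facts are standard for large $p$.

**(a)** $\mathcal N$ is normal and $H^i(Y,\mathcal O)=0$ for $i>0$. The map $\pi$ is projective, and is an isomorphism over the open orbit $\mathbb O$, which is the smooth locus [17, 18].

**(b)** The singular locus is the closure of one orbit $\mathbb O'$ of codimension two. A transversal slice at $e\in\mathbb O'$ has a Kleinian singularity, of some type $\tilde\Phi$, and $\pi$ induces its minimal resolution. The components $C_i$ of $\pi^{-1}(e)$ project isomorphically onto lines in $X$ [18].

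For the Grassmannian, $\tilde\Phi=A_1$. For the flag manifold, $C_i$ is a translate of the Schubert line of a simple root $\alpha(i)$. If $\Phi$ is simply laced, then $\tilde\Phi=\Phi$. For $\Phi=B_n,C_n,F_4,G_2$ one has $\tilde\Phi=A_{2n-1},D_{n+1},E_6,D_4$, and $i\mapsto\alpha(i)$ is the usual folding of the diagram.

**(c)** Let $\mathcal V$ be a bundle of rank $r$ on $X$, and $\mathcal D(\mathcal V)$ its sheaf of differential operators without divided powers. This is an Azumaya algebra of degree $rp^d$ on $Y$, and it restricts to $\mathcal End(F_*\mathcal V)$ on the zero section. If $\mathcal V$ is homogeneous, the elements $\xi^p-\xi^{[p]}$, $\xi\in\mathfrak g$, act as the components of $\pi$. On the flag manifold, the global sections of $\mathcal D(\mathcal O(\nu))$ form the central quotient of $\mathcal U(\mathfrak g_k)$ with parameter $\nu+\delta$ [13, §§1–3].

We draw three consequences.

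*The centre.* Suppose that $k[\mathcal N]\subset A_k\subset\Gamma(Y,\mathcal D(\mathcal V))$, and that the second inclusion becomes an equality over $\mathbb O$. Then the centre of $A_k$ is $k[\mathbb O]=k[\mathcal N]$. If the same holds for $A'_k$, then (3) gives an automorphism $f$ of $\mathcal N$ and an isomorphism of Azumaya algebras
$$\psi:\ \mathcal D(\mathcal V)|_{\mathbb O}\ \simeq\ f^*\mathcal D(\mathcal V')|_{\mathbb O}.\tag{4}$$

*Lifting $f$.* Over $\mathcal N^\circ=\mathbb O\cup\mathbb O'$, the map $\pi$ is obtained by repeatedly blowing up the reduced singular locus. Indeed, this holds for Kleinian surfaces and is compatible with smooth base change. Hence $f$ lifts to $Y$ over $\mathcal N^\circ\cap f^{-1}\mathcal N^\circ$. This open set meets $\mathbb O'$, because $f$ preserves the irreducible singular locus. We denote the lift by $\tilde f$.

*Degrees.* Let $\Sigma$ be the minimal resolution of the completed slice at $e\in\mathbb O'$, and put $\Sigma^\circ=\Sigma\setminus\bigcup C_i$. The regular surface $\Sigma$ is proper over a complete local ring with residue field $k$, and its closed fibre is a curve. Every Azumaya algebra on it therefore splits, by Tsen's theorem, the vanishing of $H^2$ and Grothendieck's existence theorem (cf. [19]). Thus $\mathcal D(\mathcal V)|_\Sigma=\mathcal End\,\mathcal E$, with $\mathcal E$ unique up to a line bundle.

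When $\mathcal V$ is a line bundle, we claim that
$$H^1(\Sigma,\mathcal End\,\mathcal E)=0,\qquad \deg\mathcal E|_{C_i}\equiv p^{d-1}\left(c_1(\mathcal V)-\tfrac12K_X\right)\cdot C_i\pmod{p^d}.\tag{5}$$
A bundle with the first property will be called *rigid*.

By (a) and the order filtration, $R^1\pi_*\mathcal D(\mathcal V)=0$. Over $\mathcal N^\circ$ the fibres have dimension at most one, so $R^1\pi_*$ is right exact and commutes with base change. This proves rigidity.

For the degree, scale the cotangent vectors to get a family $C_i\times\mathbb A^1\to Y$ that joins $C_i$ to a line in the zero section. The degree of a splitting bundle on $\mathbb P^1$, modulo its rank, is constant in this family. To see this, split the algebra over the completion at each point of $\mathbb A^1$ and compare with the generic fibre. On the zero section we may use $F_*\mathcal V$, and Grothendieck–Riemann–Roch gives
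$$c_1(F_*\mathcal V)=p^{d-1}\left(c_1(\mathcal V)+\tfrac{p-1}{2}K_X\right).$$
Since $K_X\cdot C_i$ is even, (5) follows.

### 3.2 Classification of the algebras $\mathcal L_\lambda(\mathfrak g)$

The Weyl group does not change the ideal defining $\mathcal L_\lambda$, and diagram automorphisms lift to $\mathfrak g$. This proves the implication from right to left in (1).

Conversely, let $\mathcal L_\lambda\simeq\mathcal L_\mu$. Define $\iota(\lambda)$ to be the weight of $\tilde\Phi$ with Dynkin labels
$$\iota(\lambda)_i=\langle\lambda,\alpha(i)^\vee\rangle .$$
Suppose that $\iota(\mu)\notin\mathrm{Aut}(\tilde\Phi)\,\iota(\lambda)$. For each $\sigma$ in this finite group, invert in $S$ one nonzero label of $\iota(\mu)-\sigma\iota(\lambda)$. Now reduce modulo $p$, and choose integral weights $\bar\lambda,\bar\mu$ representing $\lambda,\mu$.

For large $p$ the reduced Casimir operators generate the Harish-Chandra centre. By (c), $A_k$ and $A'_k$ are then the algebras of global sections of $\mathcal D(\mathcal V)$ and $\mathcal D(\mathcal V')$, with $\mathcal V=\mathcal O(\bar\lambda-\delta)$ and $\mathcal V'=\mathcal O(\bar\mu-\delta)$. So (4) applies.

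Choose $e\in\mathbb O'$ with $f(e)\in\mathbb O'$. Let $\mathcal E$ and $\mathcal E'$ split $\mathcal D(\mathcal V)$ and $\tilde f^*\mathcal D(\mathcal V')$ on $\Sigma$. Both are rigid, since both algebras have vanishing $R^1\pi_*$. The map $\tilde f$ matches the curves over $e$ with those over $f(e)$ by a diagram automorphism $\gamma$ of $\tilde\Phi$. As $K_X=-2\delta$, (5) gives the vectors of degrees
$$c(\mathcal E)\equiv p^{d-1}\iota(\bar\lambda),\qquad c(\mathcal E')\equiv p^{d-1}\gamma\,\iota(\bar\mu)\pmod{p^d}.$$

By (4), $\mathcal End\,\mathcal E$ and $\mathcal End\,\mathcal E'$ are isomorphic algebras on $\Sigma^\circ$. By (A.1) of the Appendix, $c(\mathcal E')\equiv w\,c(\mathcal E)$ modulo $p^d$ for some $w$ in the Weyl group of $\tilde\Phi$. Hence $\iota(\bar\mu)\equiv\gamma^{-1}w\,\iota(\bar\lambda)$ modulo $p$, contrary to the choice of $S$. We conclude that
$$\iota(\mu)\in\mathrm{Aut}(\tilde\Phi)\,\iota(\lambda).$$
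This is (1) when $\Phi$ is simply laced.

Otherwise, order $\mathbb C$ lexicographically. Every Weyl orbit contains exactly one weight with all labels nonnegative, and we take $\lambda$ and $\mu$ of this form. Then $\iota(\lambda)$ and $\iota(\mu)$ are of this form too, so they differ by a diagram automorphism of $\tilde\Phi$. These automorphisms fix the image of $\iota$ pointwise, except when $\Phi=C_3$. In that case the outer labels of $D_4$ are $(a,c,c)$, and their multiset determines $a$ and $c$. Hence $\lambda=\mu$, and Result I is proved.

## 4. Higher-spin fields and quantum AdS$_5$ space

Now $\mathfrak g=sl(4)=so(6)$. We use the labels
$$x=\Delta-2,\qquad y=j_1+j_2+1,\qquad z=j_1-j_2,\qquad r=(2j_1+1)(2j_2+1).$$
In orthogonal coordinates, $\mathcal H$ has highest weight $(-x,y,z)-\delta$. Weyl's dimension polynomial is
$$\Pi(a,b,c)=\tfrac1{12}(a^2-b^2)(a^2-c^2)(b^2-c^2).$$
The outer automorphism of $\mathfrak g$ exchanges $j_1$ and $j_2$, so their order does not affect $\mathcal L(\mathcal H)$.

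### 4.1 Massive fields

Let $X$ be the Grassmannian, that is, complexified compactified Minkowski space. Denote its tautological bundles by $\mathcal S$ and $\mathcal Q$, and put
$$\mathcal V=\mathrm{Sym}^{2j_1}\mathcal S^*\otimes\mathrm{Sym}^{2j_2}\mathcal Q\otimes\mathcal O(n),\qquad n=\Delta-\ell-4 .\tag{6}$$
The sheaf $\mathcal D(\mathcal V)$ makes sense for any $n$, because its gluing formulas are polynomial in $n$.

On the big cell it is a Weyl algebra tensored with $\mathrm{End}\,V$, where $V=V_{j_1}\otimes V_{j_2}$. This simple algebra acts faithfully on the distributions supported at the origin, $\mathbb C[P]\otimes V$, where $P$ is the $2\times2$ matrix of momenta. The factors $\mathcal S^*$, $\mathcal Q$, $\mathcal O(1)$ and the delta function have dilatation weights $\frac12,\frac12,1,4$. So this is the generalized Verma module of lowest weight $\ell+n+4=\Delta$.

In the massive range that module is irreducible and equals $\mathcal H$, energy and dilatation being conjugate over $\mathbb C$. Thus $A=\mathcal L(\mathcal H)$ is the image of $\mathcal U(\mathfrak g)$ in $B=\Gamma(X,\mathcal D(\mathcal V))$.

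Taking formal adjoints replaces $\mathcal V$ by $\mathcal V^*\otimes K_X$. This keeps the spins and sends $n$ to $-n-2\ell-4$, that is, $\Delta$ to $4-\Delta$. Together with $A\simeq A^{\rm op}$, it proves the implication from right to left in (2). We turn to the converse for two massive fields.

*Localization in momentum space.* Put $q=\det P$. We claim that
$$A[q^{-1}]=\mathcal D(GL_2)\otimes\mathrm{End}\,V,\tag{7}$$
where $GL_2=\{q\ne0\}$ and the left side is the algebra generated by $A$ and $q^{-1}$.

The dilatation and the first Lorentz $sl(2)$ act on $P$ by left multiplication. Perform the gauge transformation given by the matrix of $P$ in $V_{j_1}$. These four generators then become invariant vector fields on $GL_2$, plus constants. Hence the left side of (7) contains the central simple algebra $\mathcal D(GL_2)\otimes1$. It therefore equals $\mathcal D(GL_2)\otimes E$ for a subalgebra $E\subset\mathrm{End}\,V$.

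If $E$ were proper, Burnside's theorem would give a proper nonzero invariant subspace $V_0$. The intersection of $\mathbb C[P,q^{-1}]\otimes V_0$ with the gauge-transformed $\mathcal H$ would be a nonzero submodule of rank less than $r$ over $\mathbb C[P]$. This contradicts irreducibility and proves (7).

*Reduction.* Since $\pi$ is proper, all cohomology groups of $\mathcal D(\mathcal V)$ over $S$ are finitely generated $\mathcal U(\mathfrak g_S)$-modules. So are the kernel and cokernel of $A_S\to B_S$. By generic freeness we may assume that all these modules are $S$-free. The kernel then vanishes, since it does over $\mathbb C$. We also include in $S$ the finitely many coefficients that express the generators of the right side of (7) through $\mathfrak g$ and $q^{-1}$.

In the massive range $n+2>-1$, so we may invert $n+2+i$ for $1\le i\le2\ell$. We do all this for both fields, and we invert $x+x'$ and $x-x'$ whenever they are nonzero.

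After reduction, $n$ is represented by an integer $\bar n$ with
$$0\le\bar n+2\le p-2\ell .\tag{8}$$
From now on $\mathcal V$ is the bundle (6) with $n=\bar n$, and $\bar x=\bar n+\ell+2$.

By freeness and (c), $k[\mathcal N]\subset A_k\subset B_k=\Gamma(Y,\mathcal D(\mathcal V))$. The element $q^p$ lies in $k[\mathcal N]$, and (7) shows that $B_k/A_k$ is supported in $\{q^p=0\}$. This support is $SL_4$-invariant, so it misses $\mathbb O$. Hence (4) applies, and in particular $r=r'$.

If $x+x'=0$, we may assume $x\le0$. Then $\ell<1$, so $r\le2$, and $r$ determines the spins up to order. This is the second alternative in (2). Assume from now on that $x+x'\neq0$.

*The splitting bundle.* Fix $e\in\mathbb O'$, with exceptional line $C\subset\Sigma$. Let $\mathcal M$ split $\mathcal D(\mathcal O)$ on $\Sigma$. By (5) and $K_X=\mathcal O(-4)$, we may normalize it to have degree $2p^3$ on $C$. The bundle $\mathcal M_{\mathcal V}=\mathcal V\otimes_{\mathcal O_X}\mathcal M$ splits $\mathcal D(\mathcal V)$. This construction is exact in $\mathcal V$, and depends only on the restriction of $\mathcal V$ to a neighbourhood of the line.

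A section $s$ of $\mathcal O(1)$ with a simple zero on the line gives maps $\mathcal M_{\mathcal O(m)}|_C\to\mathcal M_{\mathcal O(m+1)}|_C$, which are locally independent of $m$. The composite of $p$ of them is multiplication by the central section $s^p$, an injection of colength $p^4$. Each map therefore has colength $p^3$, and
$$\deg\mathcal M_{\mathcal O(m)}|_C=(m+2)p^3 .$$
By (5) this bundle on $C$ is rigid, so the degrees of its summands differ by at most one. For $0\le m+2\le p$ it is thus a sum of copies of $\mathcal O$ and $\mathcal O(1)$.

Both $\mathcal S^*$ and $\mathcal Q$ have sections without zeros on the line, so near it each is an extension of $\mathcal O(1)$ by $\mathcal O$. There $\mathcal V$ has a filtration with quotients $\mathcal O(\bar n+a+b)$, where $0\le a\le2j_1$ and $0\le b\le2j_2$. By (8), $\mathcal M_{\mathcal V}|_C$ is an iterated extension of copies of $\mathcal O$ and $\mathcal O(1)$, of total degree $rp^3\bar x$.

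Such extensions split on $\mathbb P^1$. The splitting extends to $\Sigma$, because the obstructions lie in $H^1(C,\mathcal End\,\mathcal M_{\mathcal V}\otimes\mathcal O_C(2j))=0$ for $j\ge1$. Hence
$$\mathcal E:=\mathcal M_{\mathcal V}\simeq\mathcal O^{\,rp^3(p-\bar x)}\oplus\mathcal O(1)^{\,rp^3\bar x}.\tag{9}$$

*Extension to the zero section.* The automorphism $f$ preserves the singular locus $\mathbb O'\cup\{0\}$ and its singular point $0$. So $\tilde f$ is an automorphism of $Y\setminus X$, and it preserves the exceptional divisor $D$. The bundle $\mathcal O(-D)=\mathcal O(2)$ is ample and $X$ has codimension four, whence
$$Y=\mathrm{Proj}\bigoplus_{m\ge0}\Gamma\big(Y\setminus X,\mathcal O(-mD)\big).$$
Thus $\tilde f$ extends to $Y$. It restricts to an automorphism $g$ of $X=\pi^{-1}(0)$.

The algebra $\tilde f^*\mathcal D(\mathcal V')$ is split on $\Sigma$ by a bundle $\mathcal E'$ of the form (9) with $\bar x'$ in place of $\bar x$, since that form is determined by the restriction to $C$. On $\Sigma^\circ$, the isomorphism $\psi$ is conjugation by some $u:\mathcal E\otimes L\simeq\mathcal E'$, where $L\in\mathrm{Pic}\,\Sigma^\circ=\mathbb Z/2$.

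The non-trivial $L$ exchanges $\mathcal O$ and $\mathcal O(1)$. By the Krull–Schmidt theorem for the modules of sections, it would force $\bar x+\bar x'=p$. This is excluded, because $x+x'$ was inverted. So $L$ is trivial.

The entries of $u$ and $u^{-1}$ are then sections of $\mathcal O(j)$ on $\Sigma^\circ$, with $|j|\le1$. A pole of order $m\ge1$ along $C$ would have its leading coefficient in $H^0(C,\mathcal O(j-2m))=0$. Hence $\psi$ and $\psi^{-1}$ are regular on $\Sigma$.

As $e$ varies, these surfaces meet $D$ transversally, in curves that cover $D\setminus X$. A pole along $D$ would be visible on one of them. So $\psi$ extends to an isomorphism on all of $Y$.

*Reading off energy and spins.* Restrict $\psi$ to $X$ and use (c). For some integer $b$,
$$F_*\mathcal V\simeq g^*F_*\mathcal V'\otimes\mathcal O(b).$$
Twist by $\mathcal O(m)$ and take Euler characteristics. We have $g^*\mathcal O(1)=\mathcal O(1)$ and $F^*\mathcal O(1)=\mathcal O(p)$. Euler characteristics of the bundles (6) do not depend on the characteristic, and are given by the Borel–Weil–Bott theorem. We obtain
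$$\Pi(\bar x+pm,\,y,\,z)=\Pi(\bar x'+pb+pm,\,y',\,z')\qquad\text{for all }m\in\mathbb Z .\tag{10}$$
As a polynomial in $pm$, the left side has roots $-\bar x\pm y$ and $-\bar x\pm z$. Comparing the sums of the roots gives $\bar x=\bar x'+pb$. Comparing the roots then gives $y=y'$ and $|z|=|z'|$, since $y>|z|$ and $y'>|z'|$. Finally, $x-x'$ vanishes in $\mathbb F_p$, so it was not inverted and must be zero. This proves (2) for two massive fields.

### 4.2 Massless fields

We use the following facts on primitive ideals, due to Duflo, Borho–Jantzen and Joseph and collected in [15].

First, the Gelfand–Kirillov dimension of $\mathcal L(\mathcal H)$ is twice that of $\mathcal H$. It is therefore $8$ for massive and massless fields and $6$ for doubletons. This separates the doubletons from all other fields.

Next, take the simple roots $\alpha_1=e_2+e_3$, $\alpha_2=e_1-e_2$, $\alpha_3=e_2-e_3$. Let $\Lambda$ be regular, dominant and integral. The primitive ideals with infinitesimal character $\Lambda$ are the annihilators $I(w)$ of the irreducible modules $L_w$ of highest weight $w\Lambda-\delta$. With $\tau(w)=\{i:w\alpha_i>0\}$, one has:

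1. $I(s_iw)\subset I(w)$ whenever $s_iw$ is longer than $w$.
2. $I(w)\subset I(v)$ implies $\tau(w)\subset\tau(v)$.
3. $I(s_1s_2)=I(s_2)=I(s_3s_2)$.
4. The Goldie rank of $\mathcal U(\mathfrak g)/I(w)$ is a homogeneous harmonic polynomial in $\Lambda$ of degree $6-\mathrm{GKdim}\,L_w$. It is divisible by $\langle\Lambda,\alpha_i^\vee\rangle$ for each $i\in\tau(w)$.

A massless field has $\Lambda=(\ell+1,\ell,-z)$ and $w=s_2s_1s_3$. By fact 1, its ideal lies in $I(1)$, so its algebra has a unique finite-dimensional irreducible module. Its ideal also lies in $I(s_1)$ and $I(s_3)$, which are incomparable by fact 2.

Suppose that the algebra of a massive field has a finite-dimensional module. Then $(-x,y,z)$ is regular and integral, and unitarity gives $x>y-2$. The value $x=y$ is singular. The value $x=y-1$ requires $j_1j_2=0$, so that $x=|z|$, which is singular too. Hence $x>y$, which means that $\Lambda=(x,y,-z)$ and $w=s_2s_1s_3s_2$, with $\tau(w)=\{1,3\}$.

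Exactly six elements $v$ have $\tau(v)\supset\{1,3\}$, and their ideals form a chain:
$$I(s_2s_1s_3s_2)\subset I(s_1s_3s_2)\subset I(s_3s_2)=I(s_1s_2)=I(s_2)\subset I(1).$$
So this algebra has no incomparable primitive ideals. A massive and a massless field therefore never have isomorphic algebras.

For $w=s_2s_1s_3$ and $\Lambda=(a,b,c)$, the Goldie rank is a harmonic quadratic divisible by $a-b$. It is even in $c$, because the diagram automorphism fixes $w$. So it is a fixed nonzero multiple of $a^2-b^2$, which equals $2\ell+1$ for a massless field. The algebra thus determines $\ell$.

Its finite-dimensional irreducible module has dimension
$$\Pi(\ell+1,\ell,z)=\tfrac1{12}(2\ell+1)\big((\ell+1)^2-z^2\big)\big(\ell^2-z^2\big).$$
This is strictly decreasing in $z^2$ for $|z|<\ell$, so the algebra determines $|z|$ as well.

### 4.3 Doubletons

The doubleton of spin $j$ is a charge sector of the oscillator realization
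$$X_{ab}=u_a\partial_b,\qquad \sum_{a=1}^4X_{aa}=-2\pm2j ,$$
where the sign is the chirality. Its algebra is the degree-zero part of the Weyl algebra modulo this constraint (cf. [10]). No further relations occur, because that quotient is a domain of Gelfand–Kirillov dimension $6$, and its proper quotients have smaller dimension.

For $j\ge1$ there is a unique finite-dimensional irreducible module. Its dimension is $\Pi(j+1,j,j-1)=\binom{2j+1}3$, which determines $j$. For $j=0$ and $j=\frac12$ the infinitesimal character is singular and there is no such module. We separate these two cases by (3).

For $j=\frac12$, choose the chirality with $\sum X_{aa}=-3$. Then $A_k$ acts on the polynomials of degree $p-3$, a space of dimension $\binom p3$.

For $j=0$, every irreducible $A_k$-module is larger. One with nonzero $p$-character has dimension divisible by $p^3$, by the Kac–Weisfeiler–Premet theorem [20]. In a restricted one, apply the relation $X_{ba}X_{ab}=X_{bb}(X_{aa}+1)$ to the highest vector. Its weight $m\in\mathbb F_p^4$ satisfies $m_b(m_a+1)=0$ for $a<b$, and $\sum m_a=-2$. The solutions are
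$$(-2,0,0,0),\qquad(-1,-1,0,0),\qquad(-1,-1,-1,1).$$
These are the highest weights of the components of degrees $p-2$, $2p-2$ and $3p-2$ of $k[u_1,\dots,u_4]/(u_1^p,\dots,u_4^p)$, which are irreducible [21]. Their dimensions are $\binom{p+1}3$, $(2p^3+p)/3$ and $\binom{p+1}3$, all greater than $\binom p3$. The two algebras are not isomorphic, and Result II is proved.

## 5. Conclusions and outlook

The passage from a unitary field on AdS$_5$ to its tensor operator algebra loses only parity and, in the two windows, the choice of boundary condition. The algebra carries more information than the Casimir operators. For instance, the scalar with $\Delta=4$ and the Maxwell field have the same Casimir values, but their algebras are not isomorphic. Likewise, the quantum spaces $\mathcal L_{\vec\rho}(u(N_+,N_-))$ have exactly $N-1$ continuous moduli, where $N=N_++N_-$. All the non-isomorphism statements pass to real forms by complexification.

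Our results concern the algebras inside the wedge. They do not cover the analytic continuations and central extensions considered in [4], and such continuations can erase the invariants. Indeed, by (7), inverting $\det P$ in the algebra of a massive field leaves only the number $r$ of its components. It would be interesting to know whether central charges can restore the lost information, and whether Result II extends to mixed-symmetry fields in every dimension.

## Appendix: Rigid bundles on resolved Kleinian singularities

Let $\Sigma$ be as in Section 3.1. Its canonical bundle is trivial, $H^1(\Sigma,\mathcal O)=0$, and $H^2$ vanishes on all coherent sheaves. The matrix $(-C_i\cdot C_j)$ is the Cartan matrix of $\tilde\Phi$.

For a bundle $\mathcal E$, let $c(\mathcal E)$ be the weight of $\tilde\Phi$ with Dynkin labels $\deg\mathcal E|_{C_i}$. Then $c(\mathcal O(-C_i))$ is the simple root $\tilde\alpha_i$. We prove the following statement.

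*If $\mathcal E$ and $\mathcal E'$ are rigid of rank $h$, and their endomorphism algebras are isomorphic on $\Sigma^\circ$, then*
$$c(\mathcal E')\equiv w\,c(\mathcal E)\pmod h\quad\text{for some }w\in W(\tilde\Phi).\tag{A.1}$$

We shall transform both bundles into the globally generated extension studied by Artin and Verdier [22]. The transformations are instances of the twists of Seidel and Thomas [23], but we need no results from either paper.

*Reflections.* Let $\mathcal E$ be rigid and $C=C_i$. Since $H^1$ is right exact, $\mathcal E|_C$ is rigid. Hence
$$\mathcal E|_C=\mathcal O(a)^m\oplus\mathcal O(a+1)^{h-m},\qquad 1\le m\le h .$$
Let $\mathcal E_1$ be the kernel of $\mathcal E\to\mathcal O_C(a)^m$. It is a vector bundle, and it equals $\mathcal E$ on $\Sigma^\circ$. As $\deg\mathcal E|_C\equiv-m$ modulo $h$,
$$c(\mathcal E_1)=c(\mathcal E)+m\tilde\alpha_i\equiv s_i\,c(\mathcal E)\pmod h .\tag{A.2}$$
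Let $\mathcal P$ be the sheaf of endomorphisms preserving both $\mathcal E$ and $\mathcal E_1$. The chain $\mathcal E_1(-C)\subset\mathcal E(-C)\subset\mathcal E_1\subset\mathcal E$ gives
$$\mathcal End\,\mathcal E/\mathcal P=\mathcal Hom\big(\mathcal O_C(a+1)^{h-m},\mathcal O_C(a)^m\big),$$
$$\mathcal End\,\mathcal E_1/\mathcal P=\mathcal Hom\big(\mathcal O_C(a+2)^m,\mathcal O_C(a+1)^{h-m}\big).$$
Both are sums of copies of $\mathcal O_C(-1)$, which has no cohomology. Thus $\mathcal E_1$ is rigid too.

*Global generation.* Suppose that no $\mathcal E|_{C_i}$ has a summand of negative degree. We claim that $\mathcal E$ is generated by its sections.

Let $\mathcal G$ be the subsheaf that they generate. It is a quotient of a trivial bundle, so $H^1(\mathcal G)=0$, and therefore $H^0(\mathcal E/\mathcal G)=0$. The sheaf $\mathcal E/\mathcal G$ is supported on the curves, and so has Euler characteristic $\chi\le0$.

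Suppose that it is nonzero. Among its nonzero quotients with $\chi\le0$, choose one of least total multiplicity along the curves. Divide it by its maximal subsheaf of finite length, and call the result $\mathcal T$. By minimality, every proper nonzero quotient of $\mathcal T$ has $\chi\ge1$. Every proper nonzero subsheaf therefore has $\chi\le-1$.

The intersection form is negative definite, so $c_1(\mathcal T)\cdot C_i<0$ for some $i$. Riemann–Roch gives
$$\sum_j(-1)^j\dim\mathrm{Ext}^j\big(\mathcal T,\mathcal O_{C_i}(-1)\big)=-c_1(\mathcal T)\cdot C_i>0 .$$
By Serre duality there is a nonzero map $\mathcal T\to\mathcal O_{C_i}(-1)$ or a nonzero map $\mathcal O_{C_i}(-1)\to\mathcal T$. A map of the second kind is injective and its image has $\chi=0$, so it is an isomorphism. In either case $\mathcal E$ maps non-trivially to $\mathcal O_{C_i}(-1)$. This contradicts the hypothesis and proves the claim.

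*Proof of (A.1).* On $\Sigma^\circ$ the two bundles differ by a line bundle, which extends to the regular surface $\Sigma$. Twisting by a line bundle changes neither rigidity nor $c$ modulo $h$. We may therefore identify $\mathcal E$ and $\mathcal E'$ on $\Sigma^\circ$.

The module $M=\Gamma(\Sigma^\circ,\mathcal E)$ is finitely generated. After twisting by a large multiple of $\sum C_i$, both bundles have $M$ as their module of global sections. Both then contain the sheaf $\mathcal G$ generated by $M$, and agree with it on $\Sigma^\circ$.

If some $\mathcal E|_{C_i}$ has lowest degree $a<0$, replace $\mathcal E$ by $\mathcal E_1$. All global sections map to zero in $\mathcal O_{C_i}(a)^m$, so $\mathcal G\subset\mathcal E_1$. The total multiplicity of $\mathcal E/\mathcal G$ along the curves drops by $m\ge1$, so the process stops.

The final bundle has no negative summands. It is therefore generated by $M$ and equals $\mathcal G$. By (A.2), $c(\mathcal E)$ is Weyl-conjugate to $c(\mathcal G)$ modulo $h$. The same holds for $c(\mathcal E')$, and (A.1) follows.
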